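\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mb}{\overline M}
\newcommand{\m}{\mathbf m}
\newcommand{\qinv}[1]{\langle#1\rangle}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
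\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\BG}{BG}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\trop}{\mathrm{trop}}

\title{A refined correspondence theorem in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Block--G\"ottsche polynomial of any toric surface, in any genus, is a weighted count of the algebraic curves through any general configuration of points. The weight is a regular function on the Severi variety, and its tropical limit recovers the refined multiplicities. For rational curves we give a closed formula, and we lift Mikhalkin's refined count of real curves to the Witt ring of any field of characteristic zero.
\end{abstract}

\maketitle
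\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic $0$, let $\Delta$ be a convex lattice polygon, and let $\Tor(\Delta)$ be its toric surface, with dense torus $T=\Gm^2$. Fix a genus $g$ between $0$ and the number of interior lattice points of $\Delta$, and put
\[b\coloneqq|\partial\Delta\cap\Z^2|,\qquad n\coloneqq b+g-1.\]
The \emph{Severi variety} $V=V(\Delta,g)$ parametrizes the irreducible nodal curves of geometric genus $g$ with Newton polygon $\Delta$ that meet the toric boundary in $b$ distinct points. It has dimension $n$. We write $N(\Delta,g)$ for the number of these curves through $n$ general points of $T$, over an algebraically closed field.

Finer information is obtained by giving the curves weights. Welschinger \cite{We} attached a sign to each real curve, and Levine \cite{Le} generalized this sign to an element of the Grothendieck--Witt ring. For rational curves on toric del Pezzo surfaces, the resulting count in $\GW(k)$ depends only on the residue fields of the points \cite{Le,KLSW}, and it is now completely known \cite{JP,BRW}. In positive genus the count depends on the points, already over $\R$ \cite{IKS}.

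Tropical geometry suggests that something should survive for every $\Delta$ and $g$. Jaramillo Puentes and Pauli \cite{JP} proved that, for rational points over the Puiseux series in tropically general position, Levine's count is always
\begin{equation}\label{eq:JP}
N_k^{\A^1,\trop}(\Delta,g)=\frac{N(\Delta,g)-W^{\trop}(\Delta,g)}2\,h+W^{\trop}(\Delta,g)\qinv1,
\end{equation}
where $h$ is the hyperbolic form and $W^{\trop}$ is the tropical Welschinger number. Both integers in \eqref{eq:JP} are values of one polynomial. For a simple tropical curve $A$ with vertex multiplicities $m_v$, put
\[\mult(A)\coloneqq\prod_vm_v,\qquad \mult_q(A)\coloneqq\prod_v[m_v],\qquad [d]\coloneqq\frac{q^{d/2}-q^{-d/2}}{q^{1/2}-q^{-1/2}}.\]
The \emph{Block--G\"ottsche polynomial} \cite{BG} is $\BG_{\Delta,g}(q)\coloneqq\sum_A\mult_q(A)$, summed over the irreducible tropical curves of genus $g$ and degree $\Delta$ through $n$ general points of $\R^2$. Itenberg and Mikhalkin \cite{IM} showed that it does not depend on the points. Its values at $q=1$ and $q=-1$ are $N(\Delta,g)$ and $W^{\trop}(\Delta,g)$.

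This polynomial has been related to several other geometric problems. G\"ottsche and Shende \cite{GS} and Nicaise, Payne and Schroeter \cite{NPS} compared it with $\chi_y$-genera of relative Hilbert schemes. Bousseau \cite{Bo} identified it with a series of $\lambda$-class integrals over curves of all genera at least $g$. For constraints on the toric boundary and $g=0$, Mikhalkin \cite{Mi17} obtained its analogue from real curves sorted by their quantum index; see \cite{Bl,IS} for extensions.

We show that the polynomial is also a count of the $N(\Delta,g)$ curves themselves, with no tropical assumption on the points. The weight of a curve is a Laurent polynomial with coefficients in its field of definition.

\begin{thm}[Refined correspondence theorem]\label{thm:main}
For every $\Delta$ and $g$ there is a Laurent polynomial $\m(q)$, whose coefficients are regular functions on $V(\Delta,g)$ defined over $\Q$, with $\m(1)=1$ and $\m(q)=\m(q^{-1})$, and whose values $\m_C(q)$ have the following properties. Let $K$ be an algebraically closed field of characteristic $0$.
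\begin{enumerate}
\item \emph{(Invariance.)} If exactly $N(\Delta,g)$ curves of $V$ pass through $\cP\in T^n(K)$, then
\[\sum_{C\supset\cP}\m_C(q)=\BG_{\Delta,g}(q).\]
\item \emph{(Correspondence.)} Let $\K$ be the field of Puiseux series over $K$, and let $\cP\in T^n(\K)$ have valuation outside a certain finite union of hyperplanes in $\R^{2n}$. If a curve $C$ of $V$ through $\cP$ tropicalizes to $A$, then
\[\m_C(q)=\frac{\mult_q(A)}{\mult(A)}+\text{terms of positive valuation}.\]
In particular, the weights of the curves that tropicalize to $A$ add up to $\mult_q(A)$, up to such terms.
\end{enumerate}
\end{thm}

A constant function would satisfy (1). The content of the theorem is that the tropical multiplicities, which vary from one tropical curve to another, are limits of a single algebraic function, and that the error terms in (2) cancel exactly. In particular, \eqref{eq:JP} can be read off from any general configuration, also where Levine's count is not invariant.

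\begin{coro}\label{cor:main}
Let $\cP\subset T$ be a general configuration of closed points over $k$, of total degree $n$ and with arbitrary residue fields. Then
\[\sum_{C\supset\cP}\Tr_{k(C)/k}\m_C(q)=\BG_{\Delta,g}(q).\]
The values of this sum at $q=1$ and $q=-1$ are the two integers in \eqref{eq:JP}.
\end{coro}

In genus $0$ the weight is explicit. Let $u_1,\dots,u_b\in\Z^2$ be the primitive inner normal vectors of $\Delta$, each repeated according to the lattice length of its side, and put $d_{ij}\coloneqq\det(u_i,u_j)$. A curve $C$ of $V(\Delta,0)$ has a parametrization
\begin{equation}\label{eq:param}
\gamma(t)=\chi\prod_{i<b}(t-a_i)^{u_i},\qquad\chi\in T,
\end{equation}
with last boundary point $a_b=\infty$. Define
\begin{align}
J&\coloneqq\sum_\tau\ \prod_{\{i,j\}\in\tau}\frac{d_{ij}}{a_j-a_i},\label{eq:J}\\
J_q&\coloneqq\frac1{(q^{1/2}-q^{-1/2})^{b-2}}\sum_{\sigma\in S_{b-1}}\frac{q^{\Area(\sigma)}}{(a_{\sigma(2)}-a_{\sigma(1)})\cdots(a_{\sigma(b-1)}-a_{\sigma(b-2)})}.\label{eq:Jq}
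\end{align}
Here $\tau$ runs over the trees with vertex set $\{1,\dots,b-1\}$, and $\Area(\sigma)=\frac12\sum_{i<j}d_{\sigma(i)\sigma(j)}$ is the signed area of the closed polygon with successive sides $u_{\sigma(1)},\dots,u_{\sigma(b-1)},u_b$.

\begin{thm}\label{thm:rational}
For $g=0$, Theorem \ref{thm:main} holds with $\m_C(q)=J_q/J$.
\end{thm}

\begin{ex}
Take the vectors $(-1,1)$, $(-1,-1)$, $(0,-1)$, $(2,1)$, and $(a_1,a_2,a_3)=(0,z,1)$. Then
\[J_q=\frac{[2]^2}z+\frac{[3]}{1-z},\qquad \m_C(q)=\frac{q+2+q^{-1}-z}{4-z}.\]
Five rational curves pass through three general points, and $\BG_{\Delta,0}=q+3+q^{-1}$. So their five cross-ratios always satisfy $\sum1/(4-z)=1$. The limits $z\to0,1,\infty$ give the three tropical types, with refined multiplicities $[2]^2$, $[3]$ and $1$.
\end{ex}

The function $J$ also leads to a count that is refined and quadratically enriched at once. Let $\Lambda\coloneqq\Z[c,s]/(c^2-s^2-1)$, which contains $q^{\pm1/2}\coloneqq c\pm s$ and is graded by the parity of the degree in $s$. The rule $\qinv a\mapsto c+s\qinv a$ extends to a homomorphism $\kappa\mapsto q^{\kappa/2}$ from the additive group of the Witt ring $\W(k)$ to the units of $\W(k)\otimes\Lambda$ (see Subsection \ref{ss:witt}).

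\begin{df}\label{df:index}
The \emph{quadratic quantum index} of the curve \eqref{eq:param} is
\[\kappa\coloneqq\sum_{i<j<b}d_{ij}\qinv{a_j-a_i}\in\W(k(C)),\]
where now $k(C)$ is the field of definition of the curve with its labelled boundary points. Its \emph{refined quadratic weight} is $\wt(C)\coloneqq\qinv J\cdot(q^{\kappa/2})_b$, where $(\cdot)_b$ denotes the component with the same parity as $b$.
\end{df}

Let $\nu_i$ be the value at $a_i$ of the character $\det(u_i,\cdot)$ of $T$, pulled back by $\gamma$. It is the position of the $i$-th boundary point on its toric divisor. Let $\BG^\partial_\Delta(q)$ be the sum of $\mult_q(A)$ over the rational tropical curves whose first $b-1$ ends lie on prescribed general lines.

\begin{thm}[Quadratically enriched refined count]\label{thm:witt}
For general $\mu_1,\dots,\mu_{b-1}\in k^\times$,
\[\sum_C\Tr_{k(C)/k}\wt(C)=\prod_{i<b}\qinv{2,2\mu_i}\cdot s^{b-2}\,\BG^\partial_\Delta(q)\quad\text{in }\W(k)\otimes\Lambda,\]
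where the sum runs over the curves \eqref{eq:param}, up to reparametrization, with $\nu_i^2=\mu_i$ for all $i<b$.
\end{thm}

Over $\R$, the signature of $\kappa$ is twice Mikhalkin's quantum index \cite[Theorem 3]{Mi17}. For positive $\mu_i$, the signature of Theorem \ref{thm:witt} is the identity of \cite[Theorem 7]{Mi17}, with each oriented curve counted by the sign of $J$. The idea of prescribing the squares $\nu_i^2$ is Mikhalkin's.

\begin{rmk}
Theorem \ref{thm:main} is an identity in the ground field. It does not give local weights in $\GW(k)$ in positive genus, nor lower bounds for real curves. For $g>0$ we obtain $\m$ from Hodge theory and have no closed formula. We do not claim that $\m$ is unique, although there is a preferred choice over $\C$ (Remark \ref{rmk:canonical}).
\end{rmk}

Here is the idea of the proof of Theorem \ref{thm:main}. Pull the invariant volume form of $T^n$ back to the space of marked curves. Its residues at the deepest boundary points record Mikhalkin's multiplicities. We multiply them by $\mult_q(A)/\mult(A)$ and show that the results are again the residues of a logarithmic form. The ratio of the two forms depends only on the curve. Its trace is constant, because $T^n$ has only one logarithmic volume form up to scale.

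The use of traces goes back to Abel's theorem, as developed by Griffiths \cite{Gr}. The identity between quantum numbers that makes the residues compatible is the one in \cite{IM}, and our analysis of walls parallels \cite{GM,IM}. The summands of \eqref{eq:Jq} are Parke--Taylor factors. For their relation to Lie polynomials and their pushforwards along the scattering equations, see \cite{FM,ABHY}. Tree sums of the shape \eqref{eq:J} occur in gravity amplitudes \cite{FH}, and the deformation $d\mapsto[d]$ occurs in their Moyal deformation \cite{BHS}.

\section{Preliminaries and notation}

\subsection{Notation}
We use the following conventions.
\begin{itemize}
\item Varieties may be reducible, and all fields have characteristic $0$.
\item $\val$ is the order of a Puiseux series, so that the ends of tropical curves have slopes $u_1,\dots,u_b$. For $I\subset\{1,\dots,b\}$ we put $u_I\coloneqq\sum_{i\in I}u_i$.
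\item $\vol\coloneqq d\log x_1\wedge\dots\wedge d\log x_e$ on a torus $\Gm^e$.
\item $r(A)\coloneqq\mult_q(A)/\mult(A)$. This is a symmetric Laurent polynomial in $q$ with value $1$ at $q=1$ \cite{IM}.
\end{itemize}

We use Mikhalkin's correspondence theorem \cite{Mi05} in its non-Archimedean form \cite{Sh,Ty}. If $\cP\in T^n(\K)$ has valuation outside a finite union of hyperplanes, then the curves of $V$ through $\cP$ tropicalize to simple irreducible tropical curves of genus $g$ through $\val(\cP)$, and exactly $\mult(A)$ of them tropicalize to each such curve $A$.

\subsection{Logarithmic forms}
Let $Y$ be a smooth projective variety of pure dimension $e$ over an algebraically closed field, and let $D$ be a simple normal crossing divisor. The \emph{strata} are the components of intersections of components of $D$. A \emph{logarithmic form} is a section of $K_Y+D$. It has at most a simple pole along every divisor over $Y$. Its residue along a stratum $S$ is a logarithmic form $\Res_S\omega$ on $S$, defined up to a sign.

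\begin{lm}\label{lm:trace}
Let $f\colon Y\to Y'$ be a generically finite morphism of smooth projective varieties of dimension $e$, let $D'$ be a reduced divisor on $Y'$, and let $D=f^{-1}(D')_{\rm red}$. Then the trace maps $H^0(K_Y+D)$ to $H^0(K_{Y'}+D')$. If $Y'=(\PP^1)^e$ with its toric boundary, and $\psi\cdot f^*\vol\in H^0(K_Y+D)$, then $\Tr_f\psi$ is constant.
\end{lm}

\begin{proof}
The trace maps $f_*K_Y$ to $K_{Y'}$, and $D\le f^*D'$. On $(\PP^1)^e$ the bundle $K+D'$ is trivial and generated by $\vol$.
\end{proof}

\begin{lm}\label{lm:deligne}
Let $\omega\in H^0(K_Y+D)$, and let a scalar $r_\xi$ be given for each point stratum $\xi$. Assume that
\begin{equation}\label{eq:cycle}
\sum_{\xi\in Z}r_\xi\Res_\xi(\Res_Z\omega)=0
\end{equation}
for each curve stratum $Z$. Then there is $\Omega\in H^0(K_Y+D)$ with $\Res_\xi\Omega=r_\xi\Res_\xi\omega$ for all $\xi$.
\end{lm}

\begin{proof}
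This is a linear problem, so we may work over $\C$. By \cite[\S3.2]{De}, $H^0(K_Y+D)=F^eH^e(Y\setminus D)$, and the weight spectral sequence identifies
\[\operatorname{Gr}^W_{2e}H^e(Y\setminus D)=\ker\Big(\bigoplus_\xi H^0(\xi)\longrightarrow\bigoplus_ZH^2(Z)\Big)\]
by means of residues. This space has type $(e,e)$, so $F^e$ maps onto it. Condition \eqref{eq:cycle} says that $(r_\xi\Res_\xi\omega)_\xi$ lies in the kernel.
\end{proof}

\begin{lm}\label{lm:injective}
Let $Y$ be a product of spaces $\Mb_{0,l}$ and copies of $\PP^1$, with its usual boundary. A logarithmic form on $Y$ with zero residue at every point stratum is zero.
\end{lm}

\begin{proof}
The boundary divisors are products of the same kind. By induction the form has no poles, and a rational variety of positive dimension has no nonzero regular top form.
\end{proof}

\subsection{The Witt ring}\label{ss:witt}
The group $\W(k)$ is generated by the square classes $\qinv a$, subject to $\qinv a+\qinv{-a}=0$ and
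\begin{equation}\label{eq:wittrel}
\qinv a+\qinv{a'}=\qinv{a+a'}+\qinv{aa'(a+a')}.
\end{equation}
The product $(c+s\qinv a)(c+s\qinv{a'})=c^2+cs\qinv{a,a'}+s^2\qinv{aa'}$ respects both relations, so $q^{\kappa/2}$ is well defined. We need three standard facts.
\begin{enumerate}
\item[(W1)] Twist the Witt group of a function field over $k$ by the line of top differential forms. Then there is a canonical residue at each divisorial valuation. For a finite extension, the residue of a trace at a valuation is the sum of the traces of the residues at the valuations above it \cite{Fa}.
\item[(W2)] On a smooth projective curve, the traces of the residues of a Witt class twisted by a $1$-form add up to zero \cite{GHKS}.
\item[(W3)] A class in $\W(k(\mu_1,\dots,\mu_e))$ without residues on $\Gm^e$ is a $\W(k)$-linear combination of products of the $\qinv{\mu_i}$. It is determined by its image over the completion at a monomial valuation with $\Q$-independent real weights. These follow from the theorems of Milnor and Springer \cite{La}, the latter in its form for henselian fields.
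\end{enumerate}

\subsection{Tropical curves and flows}
A tropical curve is a connected metric graph $\Gamma$ with $b$ ends and a piecewise linear map to $\R^2$, which has integer slopes and is balanced at each vertex. A \emph{flow} assigns a real number to each oriented edge or end, changes sign with the orientation, and has outgoing sum zero at each vertex. The flows form a vector space $F(\Gamma)$ of dimension $b_1(\Gamma)+b-1$.

The \emph{moment} of an oriented edge of slope $w$ is $\det(w,x)$, for any point $x$ in its image. By balancing, the moments form a flow.

\begin{lm}\label{lm:flows}
Assume that no edge of $\Gamma$ has slope zero.
\begin{enumerate}
\item A bounded component of the complement of a nonempty set of vertices maps into the convex hull of the images of these vertices.
\item At any vertex, any outgoing values with sum zero are the values of a flow.
\end{enumerate}
\end{lm}

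\begin{proof}
By balancing, a general linear function has no local maximum on $\Gamma$. This gives (1). It follows that every component of the complement of a single vertex $v$ is unbounded. So every half-edge at $v$ continues to an end along a path that does not return to $v$. The unit flows along pairs of such paths give (2).
\end{proof}

\section{Tropicalization of the Severi variety}\label{sec:trop}

\subsection{A model and its cones}
In this section we work over $\overline\Q$. For $C\in V$, let $\widetilde C$ be its normalization and $a=a_1+\dots+a_b$ its boundary divisor. The logarithmic tangent bundle of $\Tor(\Delta)$ is trivial, so the normal bundle of $\widetilde C$ is $K_{\widetilde C}(a)$. Hence $V$ is smooth, with tangent space $H^0(K_{\widetilde C}(a))$ of dimension $n$.

Let $\widehat X\to V$ be the family with fibres $\widetilde C^n$, and let $X\subset\widehat X$ be the open subset with fibres $(\widetilde C\setminus a)^n$. Consider
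\[\ev\colon X\to T^n,\qquad\omega\coloneqq\ev^*\vol.\]
The map $\ev$ is \'etale at $(C,t_1,\dots,t_n)$ exactly when $H^0(K_{\widetilde C}(a-\sum t_i))=0$. This holds for general $t_i$, so
\begin{equation}\label{eq:nonzero}
\omega\text{ is nonzero at some point of every fibre of }X\to V.
\end{equation}
The degree of $\ev$ is $N(\Delta,g)$. The form $\omega$ is invariant under $S_n$, since $T$ has even dimension.

The map $\ev$ extends to a morphism $\widehat X\to(\PP^1)^{2n}$. Choose a smooth projective $\overline X\supset\widehat X$ to which it extends further. By \cite[2.24]{dJ} and resolution of singularities, there are a generically finite surjection $Y\to\overline X$ from a smooth projective variety and a simple normal crossing divisor $B\subset Y$ with two properties. First, $Y\setminus B$ maps to the locus in $X$ where the $t_i$ are distinct. Second, the curves $(\widetilde C,a_1,\dots,a_b,t_1,\dots,t_n)$ extend to a family of stable curves over $Y$. Let
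\[D\subset B\]
be the reduced preimage of the toric boundary of $(\PP^1)^{2n}$.

Each stratum $S$ of $(Y,B)$ has a cone $\Sigma_S=\R_{\ge0}^{\operatorname{codim}S}$. It parametrizes tropical curves with $n$ marked legs of slope zero, whose graph is the dual graph $\Gamma_S$ over the interior of $S$; cf.\ \cite{GrS}. Indeed, a node has a local equation $xx'=\pi$, where $\pi$ is a monomial in local equations of $B$, and this monomial defines the length of the edge. Near the node, each coordinate of $T$ is a unit times a power of $x$ times such a monomial. This defines the slope of the edge and the positions of its vertices.

Thus slopes are constant on $\Sigma_S$, lengths and positions are linear, and passing to a face contracts the edges whose lengths vanish on it. The positions of the marked legs define a linear map
\[\ev^{\trop}\colon\Sigma_S\to\R^{2n},\]
whose matrix lists the orders of the coordinates of $T^n$ along the divisors containing $S$. If a $\K$-point of $Y\setminus B$ specializes to the interior of $S$, its tropicalization is one of the curves parametrized by $\Sigma_S$.

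\subsection{Point strata}
At a point stratum $\xi$ we have $\Res_\xi\omega=\pm\det(\ev^{\trop})$. We call $\xi$ \emph{regular} if this number is nonzero. A regular point stratum of $B$ is also a point stratum of $D$.

\begin{lm}\label{lm:regular}
Let $\xi$ be regular. Then $\Gamma_\xi$ is trivalent, has first Betti number $g$, and has no bounded edge of slope zero. Let $\overline\Gamma_\xi$ be obtained by erasing the marked legs, so that the markings become points on edges or ends $e_1,\dots,e_n$. Then all vertices of $\overline\Gamma_\xi$ have nonzero multiplicity, and the values on $e_1,\dots,e_n$ are coordinates on $F(\overline\Gamma_\xi)$.
\end{lm}

\begin{proof}
Use the positions $x_1,\dots,x_n\in\R^2$ of the markings as coordinates on $\Sigma_\xi$. Let $\Gamma'$ be obtained by contracting all edges and legs of slope zero. Moments define a linear map $M\colon\R^{2n}\to F(\Gamma')$, and $\dim F(\Gamma')\le n$.

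Choose an edge or end $e_i$ of $\Gamma'$ at the $i$-th marking. Its moment is a nonzero linear function of $x_i$. These $n$ functions are independent. Hence $\dim F(\Gamma')=n$, the map $M$ is onto, and the values on the $e_i$ are coordinates. In particular $b_1(\Gamma')=g$, so all components of the stable curve are rational and the contracted edges form a forest. The slopes at a marked vertex of $\Gamma'$ are parallel, since otherwise we would find $n+1$ independent functions. Distinct markings lie at distinct vertices.

By Lemma \ref{lm:flows}(2), the moments at an $l$-valent vertex of $\Gamma'$ span a space of dimension $l-1$. They are determinants of the slopes with the position of the vertex, so $l-1$ is at most the rank of the slopes. Hence each vertex is either bivalent, or trivalent of nonzero multiplicity, and marked vertices are bivalent. The tree contracted to a vertex therefore has at most three outgoing half-edges, counting the marked leg. By stability it is a single trivalent vertex.
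\end{proof}

For regular $\xi$ we put $r_\xi\coloneqq r(\overline\Gamma_\xi)$. For all other point strata we put $r_\xi\coloneqq1$.

\subsection{Curve strata}
The invariance theorem of \cite{IM} concerns a sum over all tropical curves along a wall. We need a relation on each irreducible algebraic boundary curve separately.

\begin{prop}\label{prop:wall}
Relation \eqref{eq:cycle} holds for every curve stratum $Z$ of $(Y,B)$.
\end{prop}

\begin{proof}
Only regular point strata contribute, so assume that $Z$ contains one, say $\xi_0$. By the residue theorem on $Z$, the relation holds whenever $r_\xi$ is the same for all regular $\xi\in Z$.

Let $\overline\Gamma_Z$ be obtained from $\Gamma_Z$ by erasing the marked legs. It is a contraction of $\overline\Gamma_\xi$ for each regular $\xi\in Z$. If no edge of $\overline\Gamma_{\xi_0}$ is contracted, then all these graphs coincide, and we are done. So assume that some edge is contracted.

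\emph{Step 1: the graph $\overline\Gamma_Z$.} Let $F=F(\overline\Gamma_{\xi_0})$, and let $M\colon\R^{2n}\to F$ be the moment map. The position of each vertex of $\overline\Gamma_{\xi_0}$ is determined by the adjacent moments. So the length of the contracted edge is a nonzero linear function on $F$. Let $F_0$ be its kernel. The facet $\Sigma_Z$ then spans the hyperplane $M^{-1}(F_0)$.

This hyperplane contains $\ker M$, which consists of the motions that slide the markings along their edges and fix all vertices. Hence, in the interior of $\Sigma_Z$, no marking meets a vertex or another marking, and no $e_i$ is contracted. Every cycle contains some $e_i$, since it carries a nonzero flow. So the contracted edges form a forest, and $F(\overline\Gamma_Z)=F$.

The slopes at each vertex of $\overline\Gamma_Z$ span $\R^2$. By Lemma \ref{lm:flows}(2), the concurrence of the edges at an $l$-valent vertex imposes $l-3$ independent linear conditions on $F$. They all hold on $F_0$. Hence $l\le4$, and the condition at each $4$-valent vertex is an equation of $F_0$.

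Let $w_1,\dots,w_4$ be the outgoing slopes at such a vertex, let $\delta_{ij}=\det(w_i,w_j)$, and let $f_1,\dots,f_4$ be the outgoing values of a flow. Since $\delta_{34}w_2+\delta_{42}w_3+\delta_{23}w_4=0$, the condition is
\[\alpha(f)\coloneqq-(\delta_{34}f_2+\delta_{42}f_3+\delta_{23}f_4)=0.\]
Balancing gives
\begin{equation}\label{eq:deltas}
\delta_{12}=\delta_{23}-\delta_{42},\qquad\delta_{13}=\delta_{34}-\delta_{23},\qquad\delta_{14}=\delta_{42}-\delta_{34}.
\end{equation}

\emph{Step 2: parallel slopes.} Suppose that $\delta_{12}=0$. The resolution $12|34$ of the vertex has multiplicity zero, so it does not occur at a regular stratum. The other two resolutions have the same pair of vertex multiplicities, because $\delta_{14}=-\delta_{13}$ and $\delta_{42}=\delta_{23}$. So if every $4$-valent vertex has two parallel slopes, then $r_\xi$ is the same for all regular $\xi\in Z$, and we are done.

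\emph{Step 3: a vertex without parallel slopes.} Suppose that all $\delta_{ij}$ with $i\ne j$ are nonzero at a $4$-valent vertex $v$. We claim that there is no other $4$-valent vertex $v'$. By Lemma \ref{lm:flows}(1), at most one half-edge at $v$ leads into a bounded component of $\overline\Gamma_Z\setminus\{v,v'\}$. Two of the others give a flow with $f_i=1$ and $f_j=-1$, which vanishes on the remaining half-edges at $v$ and on all half-edges at $v'$. This flow lies in $F_0$. But by \eqref{eq:deltas}, $\alpha$ takes on it the value $\pm\delta_{i'j'}\ne0$, where $\{i',j'\}$ is the complement of $\{i,j\}$. This proves the claim.

The four special points on the component of $v$ are distinguished by their slopes. Their cross-ratio defines a nonconstant morphism $\lambda\colon Z\to\Mb_{0,4}$. The preimage of the boundary consists of the point strata at which $v$ is resolved.

Put $\Phi=\alpha\circ M$. Here $M(x)$ is the flow on $\overline\Gamma_Z$ whose value on $e_i$ is the moment determined by $x_i$. So $\Phi$ computes $\alpha$ of the moment flow on $\Sigma_\xi$, for every point stratum $\xi\in Z$. Choose a monomial $\mu$ on $T^n$ whose tropicalization is a nonzero multiple of $\Phi$. Since $\ker\Phi$ is spanned by $\ev^{\trop}(\Sigma_Z)$, the form $\Res_Z\omega$ is a nonzero multiple of $d\log(\mu|_Z)$. Thus, up to a factor independent of $\xi$, the residue $\Res_\xi(\Res_Z\omega)$ is the value of $\Phi$ on the generator of $\Sigma_\xi$ that is not in $\Sigma_Z$.

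If $v$ is not resolved at $\xi$, this value is zero. Suppose that it is resolved as $12|34$, with a new edge of length $\ell$. Place the vertex carrying $w_1,w_2$ at the origin. The other vertex is at $\ell(w_3+w_4)$, so $f_2=0$ and $f_3=-f_4=\ell\delta_{34}$. By \eqref{eq:deltas},
\[\Phi=\ell\,\delta_{12}\delta_{34}.\]
On the generator in question, $\ell$ is the order of the smoothing parameter of the new node along $Z$. This is the ramification index of $\lambda$ at $\xi$. In particular $\xi$ is regular, and
\[r_\xi=r'\,\frac{[\delta_{12}][\delta_{34}]}{\delta_{12}\delta_{34}},\]
where $r'$ is the contribution of the other vertices. The remaining resolutions are obtained by permuting $2,3,4$ cyclically. So the sum \eqref{eq:cycle} is a multiple of
\[r'\deg(\lambda)\big([\delta_{12}][\delta_{34}]+[\delta_{13}][\delta_{42}]+[\delta_{14}][\delta_{23}]\big).\]
This vanishes by \eqref{eq:deltas} and the identity $[x-z][y]+[y-x][z]+[z-y][x]=0$.
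\end{proof}

\section{The refined correspondence theorem}

We first reduce invariance to the constancy of a trace.

\begin{lm}\label{lm:reduce}
Let $\m$ have regular coefficients on $V$ and satisfy part (2) of Theorem \ref{thm:main}. If the trace of $\m$ along $\ev\colon X\to T^n$ is constant, then $\m$ satisfies part (1).
\end{lm}

\begin{proof}
Evaluate the trace at a $\K$-point with general valuation, and drop the terms of positive valuation. By Mikhalkin's theorem, the constant is $\sum_A\mult(A)r(A)=\BG_{\Delta,g}$.

Now suppose that exactly $N=N(\Delta,g)$ curves pass through $\cP$. Then $\ev^{-1}(\cP)$ is finite and has at least $N$ points. Over the henselization of $T^n$ at $\cP$, each of these points lies on its own finite dominant piece of $X$. The degrees of the pieces add up to at most $N$. Since the base is normal, there are exactly $N$ pieces and each is a section. These sections exhaust the generic fibre, so the value of the trace at $\cP$ is $\sum_C\m_C$.
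\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Expand $r_\xi-1$ in the polynomials $q^j-2+q^{-j}$ with $j\ge1$. Curve strata of $D$ are curve strata of $B$, and all regular point strata are strata of $D$. So by Proposition \ref{prop:wall} we can apply Lemma \ref{lm:deligne} to each coefficient, on the pair $(Y,D)$. Adding $\omega$, we obtain a symmetric
\[\Omega(q)\in H^0(K_Y+D)[q^{\pm1}],\qquad\Omega(1)=\omega,\qquad\Res_\xi\Omega=r_\xi\Res_\xi\omega.\]
Average the rational function $\Omega/\omega$ over the fibres of $Y\to\overline X$, and then over $S_n$. Call the result $\m$. By Lemma \ref{lm:trace}, the trace of $\m$ along $\ev$ is constant. By the same lemma, $\m\omega$ is regular on $X$ and has at most simple poles along $\widehat X\setminus X$.

\emph{The function $\m$ depends only on the curve.} Divide $\m\omega$ and $\omega$ by a local volume form on $V$, and restrict to a fibre $\widetilde C^n$. We obtain $S_n$-invariant $n$-forms with at most simple poles along the divisors $t_i=a_j$. The space of such forms is
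\[\textstyle\bigwedge^nH^0(K_{\widetilde C}(a)),\]
which has dimension one. Hence $\m$ is constant on the fibres and descends to $V$. By \eqref{eq:nonzero}, it is regular at some point of each fibre of the smooth morphism $X\to V$. So it is regular on $V$.

\emph{Correspondence.} Choose a hypersurface in $T^n$ containing $\ev(B)\cap T^n$, outside of which $X$ and $Y$ are finite \'etale over $T^n$. Let $H\subset\R^{2n}$ be an $S_n$-invariant finite union of hyperplanes that contains the tropicalization of this hypersurface, the hyperplanes in Mikhalkin's theorem, and all cones $\ev^{\trop}(\Sigma_S)$ of dimension less than $2n$.

Let $\val(\cP)\notin H$. Then every $\K$-point of $Y$ above a reordering of $\cP$ specializes to a regular point stratum $\xi$. The tropicalization $A$ of the corresponding curve has type $\overline\Gamma_\xi$. At $\xi$ the form $\omega$ generates $K_Y+D$, so $\Omega/\omega$ is regular there, with value $r_\xi=r(A)$. Thus $\m_C$ is an average of elements that equal $r(A)$ up to positive valuation. This proves (2), and Lemma \ref{lm:reduce} gives (1).

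\emph{Field of definition.} The function $\m$ is defined over a number field, and the argument applies to every embedding $\overline\Q\to K$. So all Galois conjugates of $\m$ satisfy (1) and (2). We replace $\m$ by their average.
\end{proof}

Corollary \ref{cor:main} follows by grouping the curves over $\overline k$ into Galois orbits.

\begin{rmk}\label{rmk:canonical}
Over $\C$, Deligne's splitting gives a functorial subspace $I^{2n,2n}\subset F^{2n}$ that maps isomorphically onto $\operatorname{Gr}^W_{4n}$. There is a unique $\Omega$ with coefficients in this subspace and with the required residues. Pulling back to another model multiplies the residues of $\Omega$ and $\omega$ at a point stratum by the same integer. So this choice of $\m$ does not depend on $Y$. We do not know whether it is defined over $\Q$.
\end{rmk}

\section{Rational curves}

Normalize \eqref{eq:param} by $a_1=0$ and $a_2=1$. The curves with labelled boundary points are then parametrized by $\cM\coloneqq M_{0,b}\times T$. Put
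\[\eta_0\coloneqq da_3\wedge\dots\wedge da_{b-1},\qquad\eta\coloneqq\eta_0\wedge d\log\chi_1\wedge d\log\chi_2.\]

\subsection{Leading terms}
A point stratum of $\Mb_{0,b}$ is a trivalent tree $A$, which we root at the leaf $b$. Each vertex $v$ has two descending branches, with sets of leaves $I_v$ and $I_v'$. Choose $i\in I_v$ and $j\in I'_v$, and put
\[y_v\coloneqq a_j-a_i,\qquad d_v\coloneqq\det(u_{I_v},u_{I'_v}).\]
The ratios $y_v/y_{v^+}$, where $v^+$ is the parent of $v$, are local coordinates at $A$. Changing $i$ and $j$ multiplies $y_v$ by a function with value $1$ at $A$. The form $\eta_0/\prod_vy_v$ generates the logarithmic canonical bundle near $A$ and has residue $\pm1$.

\begin{lm}\label{lm:leading}
The functions $J\prod_vy_v$ and $J_q\prod_vy_v$ are regular at $A$, with values $\prod_vd_v$ and $\prod_v[d_v]$. The form $J_q\eta_0$ is logarithmic, $J_q$ is a symmetric Laurent polynomial in $q$, and $J_1=J$.
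\end{lm}

\begin{proof}
Let $\tau$ be a tree on $\{1,\dots,b-1\}$. Then $\prod_vy_v/\prod_{\{i,j\}\in\tau}(a_j-a_i)$ is a unit times a monomial in the local coordinates. The exponent of $y_v/y_{v^+}$ is $|I_v\cup I'_v|-1$ minus the number of edges of $\tau$ inside $I_v\cup I_v'$. It is nonnegative. All exponents vanish exactly when $\tau$ has one edge between $I_v$ and $I'_v$ for each $v$. Summing over these trees gives the value for $J$.

The terms of \eqref{eq:Jq} correspond to oriented paths $\tau$. Those that survive are the orders in which $I_v$ and $I'_v$ are adjacent blocks for each $v$. Put $\epsilon_v=1$ if $I_v$ comes first, and $\epsilon_v=-1$ otherwise. Such an order contributes $\prod_v\epsilon_vq^{\epsilon_vd_v/2}$ to the sum. This gives the value for $J_q$.

Every boundary divisor contains a point stratum, so both forms are logarithmic. By Pick's theorem $\sum_vd_v\equiv b\pmod2$, so $\prod_v[d_v]$ is a symmetric Laurent polynomial in $q$. The remaining claims follow because the map to the residues is injective, by Lemma \ref{lm:injective}.
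\end{proof}

If all $b$ points $a_i$ are finite, define $\widehat J_q$ as in \eqref{eq:Jq}, but summing over cyclic orders and with the denominators $-\prod_{i\in\Z/b}(a_{\sigma(i+1)}-a_{\sigma(i)})$. This expression does not depend on the labelling, and $a_b^2\widehat J_q\to J_q$ as $a_b\to\infty$. A M\"obius transformation $t\mapsto(\alpha t+\beta)/(\alpha't+\beta')$ multiplies it by
\begin{equation}\label{eq:covariance}
(\alpha\beta'-\alpha'\beta)^{-b}\prod_i(\alpha'a_i+\beta')^2.
\end{equation}
Hence $J_q/J$ depends only on the curve.

\subsection{The Jacobian of the evaluation map}
On $M_{0,b+n}\times T$, where now $n=b-1$, put $\Theta\coloneqq\bigwedge_{j<b}d\log\prod_{i}(t_i-a_j)$.

\begin{lm}\label{lm:jacobian}
We have $\bigwedge_{i<b}d\log\nu_i=\pm J\eta$ and $\omega=\pm\Theta\wedge J\eta$.
\end{lm}

\begin{proof}
Let $L$ be the symmetric matrix of size $b-1$ with zero row sums and $L_{ij}=d_{ij}/(a_j-a_i)$ for $i\ne j$. From $\nu_i=\chi^{\det(u_i,\cdot)}\prod_{j\ne i,b}(a_i-a_j)^{d_{ij}}$ we get
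\[d\log\nu_i=\det(u_i,d\log\chi)+\sum_jL_{ij}\,da_j.\]
Choose coordinates on $T$ with $u_b=(0,-1)$. Since $\sum_jL_{ij}a_j=\det(u_i,-u_b)$, the column of $d\log\chi_2$ in the Jacobian matrix equals the second column of $L$ modulo the later columns. Adding all other rows to the first leaves in it only an entry $\pm1$, in the column of $d\log\chi_1$. So the determinant is, up to sign, a principal minor of $L$ of size $b-2$. By Kirchhoff's matrix-tree theorem it is $\pm J$.

The pullback of the volume form of $T$ by $\gamma(t_i)$ is $dt_i\wedge\phi(t_i)$ plus terms without $dt_i$, where
\[\phi(t)=\det\Big(\sum_j\frac{u_j}{t-a_j},\ d\log\chi-\sum_j\frac{u_j\,da_j}{t-a_j}\Big)=\sum_{j<b}\frac{d\log\nu_j}{t-a_j}.\]
The last equality holds because both sides vanish at infinity, have only simple poles, and have the same residues. A top form must contain every $dt_i$. Therefore
\[\omega=\pm\det\Big(\frac1{t_i-a_j}\Big)\,dt_1\wedge\dots\wedge dt_n\wedge\bigwedge_{j<b}d\log\nu_j=\pm\Theta\wedge J\eta.\qedhere\]
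\end{proof}

\subsection{Proof of the closed formula}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
By \eqref{eq:nonzero} and Lemma \ref{lm:jacobian}, $J$ does not vanish at any curve of $V$. So $\m=J_q/J$ is regular on $V$. Let $Y_0=\Mb_{0,b+n}\times(\PP^1)^2$, with its usual boundary. The cones and the maps $\ev^{\trop}$ are defined as in Section \ref{sec:trop}. The form
\[\Omega\coloneqq\m\omega=\pm\Theta\wedge J_q\eta\]
is logarithmic on $Y_0$. Let $\xi$ be a point stratum, with image $A$ in $\Mb_{0,b}$. By Lemma \ref{lm:leading} there is a number $\theta_\xi$ with
\[\Res_\xi\Omega=\theta_\xi\prod_v[d_v],\qquad\Res_\xi\omega=\theta_\xi\prod_vd_v.\]
If $\xi$ is regular, then $\m$ is regular at $\xi$ with value $r(A)$. This gives part (2) of Theorem \ref{thm:main} as before. If $\xi$ is not regular, then $\Res_\xi\Omega=0$.

Suppose that $\Omega$ has a pole along a divisor $E$ over $Y_0$. The generic point of the centre of $E$ lies in the interior of a boundary stratum $S$. Write $\Omega$ there as a regular function times a generator of the logarithmic canonical bundle. The generator has at most a simple pole along $E$, so the function does not vanish on the centre. Hence $\Res_S\Omega\ne0$. By Lemma \ref{lm:injective}, $S$ contains a regular point stratum, so $\ev^{\trop}$ is injective on $\Sigma_S$. The valuation $E$ defines a nonzero point of $\Sigma_S$. Thus some coordinate of $T^n$ has a zero or a pole along $E$.

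So on a resolution of $Y_0\dashrightarrow(\PP^1)^{2n}$, all poles of $\Omega$ are simple and lie over the toric boundary. By Lemma \ref{lm:trace} the trace of $\m$ is constant; labelling the boundary points only multiplies it by a fixed integer. Lemma \ref{lm:reduce} completes the proof.
\end{proof}

\section{Quadratic enrichments}

\subsection{The weight is well defined}
By \eqref{eq:wittrel},
\[\qinv{a_i^{-1}-a_j^{-1}}=\qinv{a_j-a_i}+\qinv{a_i}-\qinv{a_j}.\]
Consider $\sum_{i<j}d_{ij}\qinv{a_j-a_i}$ for any collection of vectors with sum zero, omitting the terms that involve a point at infinity. Since $\sum_jd_{ij}=0$, the formula shows that this class is invariant under $t\mapsto-1/t$. So a M\"obius transformation of determinant $\delta$ multiplies $\kappa$ by $\qinv\delta$. In $q^{\kappa/2}$, this replaces $s$ by $\qinv\delta s$. By \eqref{eq:covariance}, $\qinv J$ is multiplied by $\qinv\delta^b$. Hence $\wt(C)$ depends neither on the coordinate nor on which boundary point is placed at infinity.

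The map $\mu=(\nu_1^2,\dots,\nu_{b-1}^2)\colon\cM\to\Gm^{b-1}$ is generically finite, by Lemma \ref{lm:jacobian}. Let
\[R\in\W(k(\mu_1,\dots,\mu_{b-1}))\otimes\Lambda\]
be the trace of the weight of the generic curve. Where the map is finite \'etale, $R$ specializes to the sum in Theorem \ref{thm:witt}. So it suffices to compute $R$. By Lemma \ref{lm:jacobian}, $R\otimes\vol$ is the trace of $(q^{\kappa/2})_b\otimes\eta$, up to a constant form of rank one.

\subsection{Invariance}
The following lemma will cancel the contribution of reducible curves.

\begin{lm}\label{lm:cancel}
Let $\gamma_1,\gamma_2\colon\PP^1\dashrightarrow T$ be defined over a field $F$, with $F$-rational boundary points. Assume that $(f_1,f_2)=(\gamma_1(t)/\gamma_2(t'))^2$ is generically finite. Then the trace of $\qinv1\otimes dt\wedge dt'$ from $F(t,t')$ to $F(f_1,f_2)$ is zero.
\end{lm}

\begin{proof}
A M\"obius transformation multiplies $dt$ by a constant times a square, so we may assume that all boundary points are finite. Choose the coordinates of $T$ so that the first has a zero or pole at every boundary point. Let $F'=F(g_1,g_2)$ with indeterminates $g_1,g_2$. Let $G$ be the smooth projective model of the curve $\{f_1=g_1\}\subset\PP^1\times\PP^1$ over $F'$. We apply (W2) to
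\[\qinv{f_2-g_2}\otimes\theta,\qquad\theta\coloneqq\frac{dt\wedge dt'}{d\log f_1}.\]
Where neither $t$ nor $t'$ is a boundary point, $\theta$ has even order. The only contribution there comes from the zeros of $f_2-g_2$. It is the trace in question, up to a form of rank one.

At the remaining points of $G$, both $t$ and $t'$ are boundary points. In suitable formal coordinates $x,x'$ at such a pair,
\[f_1^{\pm1}=c_0\,(x^{p}x'^{-p'})^{2d},\]
with $c_0\in F^\times$, $d>0$, and $p,p'$ positive and coprime. Choose $\alpha,\beta$ with $\alpha p-\beta p'=1$. The completion of $G$ is given by
\[x=\zeta^\alpha z^{p'},\qquad x'=\zeta^\beta z^p,\qquad c_0\zeta^{2d}=g_1^{\pm1},\]
with residue field $F'(\zeta)$ and uniformizer $z$. The leading term of $\theta$ is $\zeta^{\alpha+\beta}z^{p+p'-1}dz$, up to $F^\times$. Since $f_2$ has even orders in $x$ and $x'$, the function $f_2-g_2$ has even order in $z$ and leading coefficient in $F'(\zeta^2)$.

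If $p+p'$ is odd, the residue is zero. Otherwise $p$ and $p'$ are both odd, so $\alpha+\beta$ is odd. The residue is then $\qinv{\zeta e}$ with $e\in F'(\zeta^2)$, and its trace to $F'(\zeta^2)$ is hyperbolic.
\end{proof}

\begin{lm}\label{lm:divisors}
Let $E$ be a divisorial valuation of $k(\cM)$ above a prime divisor of $\Gm^{b-1}$, with no centre on $\cM$. Then the centre of $E$ on $\Mb_{0,b}$ is a boundary divisor $D_I$, where either $u_I=0$, or $I=\{i,j\}$ and $u_i=u_j$. If the labels are chosen so that $1,b\notin I$, then $E$ is the divisor $D_I\times T$.
\end{lm}

\begin{proof}
All $\nu_i$ are units at $E$, including $\nu_b$, because $\prod_i\nu_i=\pm1$ by Weil reciprocity. Their reductions $\bar\nu_i$ generate a field of transcendence degree $b-2$. The tropical curve of $E$ is a tree whose ends have moment zero. So all moments vanish, and every edge of nonzero slope lies on a line through the origin.

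Subdivide so that the preimage of the origin is a subgraph. Call the components of its complement \emph{branches}. Call a vertex \emph{central} if it maps to the origin and is adjacent to a branch. Let $\beta\le b$ be the number of branches, and let $\beta_0\ge1$ be the number of central vertices.

Each branch maps to an open ray and contains an end, and all its ends have the same slope $u$. The character $\det(u,\cdot)$ has no zeros or poles on the corresponding components of the special fibre. So all ends of a branch have the same $\bar\nu_i$. At each central vertex, Weil reciprocity gives a monomial relation with nonzero exponents between the values on the adjacent branches. Central vertices and branches form a forest in which each central vertex has at least two neighbours. Hence these relations are independent, and
\[b-2\le\beta-\beta_0.\]
Since the $u_i$ are primitive and the curve is stable, three cases remain. If $(\beta,\beta_0)=(b,1)$, there is a single vertex, at the origin, and $E$ has a centre on $\cM$. If $(\beta,\beta_0)=(b,2)$, two central vertices are joined by an edge of slope zero. If $(\beta,\beta_0)=(b-1,1)$, one edge of weight two leaves the central vertex and splits into two equal ends.

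In the last two cases the centre lies in the interior of a divisor $D_I$ as stated. If $1,b\notin I$, then $a_1,a_2,a_b$ have distinct images on a central component, so $\chi$ is a unit at $E$. The $\nu_i$ are regular along the interior of $D_I\times T$, which has dimension $b-2$. So the centre is all of $D_I\times T$.
\end{proof}

\begin{prop}\label{prop:unramified}
The class $R$ has no residues on $\Gm^{b-1}$.
\end{prop}

\begin{proof}
We use (W1). The class $(q^{\kappa/2})_b\otimes\eta$ has no residues on $\cM$. Let $E$ be as in Lemma \ref{lm:divisors}. If $u_I=0$, we take $I$ to be the smaller of the two parts.

If $I=\{i,j\}$, then $d_{ij}=0$. So $\kappa$ is unramified and $\eta$ is a unit along $E$, and the residue is zero.

Otherwise $u_I=0$ and both parts have at least three elements. Choose the labels so that $1,2,b\notin I$, and write
\[a_i=t+\frac{\varepsilon}{t'-a_i'}\qquad(i\in I),\]
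where three of the $a'_i$ are fixed constants. Then $E=\{\varepsilon=0\}$ and $k(E)=F(t,t')$, where $F$ is generated by $\chi$, the $a_i'$, and the $a_j$ with $j\notin I$. The Jacobian of this substitution is a constant times
\[\varepsilon^{|I|-2}\prod_{i\in I}(t'-a_i')^{-2}.\]
Over the completion at $E$, the terms of $\kappa$ with exactly one index in $I$ cancel, because $u_I=0$. By M\"obius invariance, the terms with both indices in $I$ add up to $\qinv\varepsilon\sum_{i<j}d_{ij}\qinv{a_j'-a_i'}$. So the residue at $E$ is the product of $\qinv1\otimes dt\wedge dt'$ with a twisted class defined over $F$.

Put $\gamma_1(t)=\chi\prod_{j\notin I,\,j<b}(t-a_j)^{u_j}$ and $\gamma_2(t')=\prod_{i\in I}(t'-a'_i)^{u_i}$. On $E$ we have $\nu_j\in F$ for $j\notin I$, and
\[\nu_i\in F^\times\cdot\big(\gamma_1(t)/\gamma_2(t')\big)^{\det(u_i,\cdot)}\quad\text{for }i\in I.\]
So the trace of the residue factors through the field $F(f_1,f_2)$ of Lemma \ref{lm:cancel}, and it vanishes.
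\end{proof}

\subsection{Proof of the quadratically enriched refined count}

\begin{proof}[Proof of Theorem \ref{thm:witt}]
By Proposition \ref{prop:unramified} and (W3), we may compute $R$ over the completion $\widehat K$ of $k(\mu)$ at a monomial valuation with $\Q$-independent weights. Take a solution over an algebraic closure of $\widehat K$. The valuations of its $\nu_i$ are $\Q$-independent, and they are combinations of $\val\chi$ and the edge lengths of its tropical curve. So there are $b-3$ edges, and the tropical curve is a trivalent tree $A$.

Normalize the coordinate so that $y_v=1$ at the vertex adjacent to the leaf $b$. Let $z$ be the system of coordinates formed by $\chi$ and the other $y_v$. Then $\nu=\pm z^Q$, up to power series with constant term $1$ in the local coordinates at $A$. The integer matrix $Q$ is invertible over $\Q$, and by Lemmas \ref{lm:leading} and \ref{lm:jacobian},
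\[|\det Q|=\prod_v|d_v|=\mult(A).\]
Extracting roots, we absorb the power series into $z$. This is an invertible formal change of coordinates that preserves square classes. So the solutions of type $A$ exist exactly when there is a tropical curve of this type with moments $\val(\mu)/2$, and then they form the \'etale algebra
\[\mathcal E=\widehat K[z^{\pm1}]/(z^{2Q}-\mu).\]

Order the branches at each vertex so that $d_v=m_v>0$. Over $\mathcal E$ we have $\qinv J=\prod_v\qinv{m_vy_v}$ and $\kappa=\sum_vm_v\qinv{y_v}$. Write $(c+s)^{m_v}=c_v+s[m_v]$, where $c_v$ and $[m_v]$ are even in $s$. There are $b-2$ vertices, so
\[\wt=\qinv{\mult(A)}\sum_{|U|\text{ even}}\ \prod_{v\in U}c_v\qinv{y_v}\prod_{v\notin U}s[m_v],\]
where $U$ runs over sets of vertices.

A nonempty $U$ of even size contains a vertex $v$ whose $y_v$ is one of the coordinates $z$. The algebra $\mathcal E$ is a quadratic extension of the subalgebra generated by $y_v^{\pm2}$ and the other coordinates and their inverses. The trace of the term of $U$ to this subalgebra is hyperbolic. So only $U=\emptyset$ contributes.

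Let $l_1,\dots,l_{b-1}$ be the elementary divisors of $Q$. Then $\mathcal E=\bigotimes_i\widehat K[x_i]/(x_i^{2l_i}-\mu_i')$, where the $\mu'_i$ form another basis of the group of monomials in $\mu$. The trace form of the $i$-th factor is Witt equivalent to $\qinv{2l_i}\qinv{1,\mu_i'}$. The product $\prod_i\qinv{1,\mu'_i}$ is the sum of all monomials modulo squares, so it does not depend on the basis. Hence
\[\Tr_{\mathcal E/\widehat K}\qinv1=\qinv{\mult(A)}\prod_{i<b}\qinv{2,2\mu_i}.\]
The two factors $\qinv{\mult(A)}$ cancel, and the curves that tropicalize to $A$ contribute
\[\prod_{i<b}\qinv{2,2\mu_i}\cdot s^{b-2}\mult_q(A).\]
Summing over $A$ proves the theorem.
\end{proof}

\end{document}
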